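# High Temperature Ising Models Are Equivalent to Gaussian Matrix Denoising, with an Application to Hidden Clique Inference

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare $m$ independent samples from an Ising model on $n$ spins with one observation of its interaction matrix in Gaussian noise. For zero field models with bounded interaction norm, bounded covariance and rapid Glauber mixing, each experiment can simulate the other in polynomial time once $m\ge n\,\mathrm{polylog}(n)$. The total variation error vanishes, and the sample size changes by a polylogarithmic factor. No sparsity, rank or sign condition is imposed, and the range of $m$ is optimal up to logarithms. Hence every testing, recovery and estimation problem over these models has the same statistical and computational thresholds as its Gaussian version, up to logarithms. As an application, we derive planted clique lower bounds for the planted random field Curie-Weiss model at weak coupling. The proof yields two tools: (1) a gradient step for logistic data that preserves an exactly Gaussian law around the unknown parameter; (2) a Hubbard-Stratonovich transformation that can be carried out with unknown couplings.

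## 1. Introduction

We study the relation between inference from spins and inference from Gaussian data. For a symmetric $n\times n$ matrix $J$ with zero diagonal, the Ising model is
$$\mu_{J}(\sigma)\propto\exp\big(\tfrac12\sigma^\top J\sigma\big),\qquad\sigma\in\{-1,1\}^n .$$
In the *Ising experiment* we observe $m$ independent samples from $\mu_J$. In the *Gaussian experiment with precision $M$* we observe
$$Y_{ij}=J_{ij}+M^{-1/2}W_{ij},\qquad i\ne j,$$
where the $W_{ij}$ are independent standard Gaussians. We write $\gamma_{J,M}$ for the law of $Y$.

**Definition 1.1 (Reduction).** A reduction from $(P_J)$ to $(Q_J)$ over $\Theta$ with error $\epsilon$ is a randomized polynomial time algorithm that is not given $J$. For every $J\in\Theta$, it maps a draw from $P_J$ to an output whose law is within total variation distance $\epsilon$ of $Q_J$.

Time is measured in $n$ and $m$. We allow real arithmetic, spectral decompositions and sampling from fixed univariate laws; see [21, 22] for such conventions.

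**Definition 1.2 (High Temperature Classes).** For $\Lambda\ge1$, let $\mathcal J(\Lambda)$ be the set of $J$ with
$$\|J\|\le\Lambda,\qquad \mathbb E_J[\sigma\sigma^\top]\preceq\Lambda I .$$
Let $\mathcal H(\Lambda)\subset\mathcal J(\Lambda)$ consist of those $J$ for which, from every initial state, $t$ steps of Glauber dynamics give a law within total variation $\Lambda ne^{-t/(\Lambda n)}$ of $\mu_J$.

If $\lambda_{\max}(J)-\lambda_{\min}(J)\le1-\epsilon$, then the covariance is at most $I/\epsilon$ [15], and each Glauber step contracts relative entropy by a factor $1-\epsilon/n$ [2, 13]. Thus $J\in\mathcal H(2/\epsilon)$. This covers the Curie-Weiss model at every subcritical temperature, and the Sherrington-Kirkpatrick model at inverse temperature below $1/4$. By Lemma III.3, it is also enough to assume Dobrushin's condition $\max_i\sum_j|J_{ij}|\le\omega<1$.

### 1.1 Motivations

He, Liu and Fan [18] determine rates for finding a hidden Curie-Weiss clique among independent spins. At high temperature their rates resemble those of Gaussian sparse PCA. They ask whether methods designed for continuous data keep their guarantees on discrete data. They also leave computational lower bounds open, noting that the known reductions depend on Gaussianity.

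Both questions concern the Ising experiment as a whole, and a comparison of experiments addresses them for all structures and losses at once. The difficulty is the dimension. There are about $n^2/2$ parameters, and we want $m$ close to $n$. In this range the sufficient statistic is far from Gaussian. Even for Gaussian data, the empirical covariance can be told apart from a Gaussian matrix when $m\ll n^3$ [11].

### 1.2 Contributions

- **(From spins to Gaussians)** On $\mathcal J(\Lambda)$, Ising samples can be turned into a Gaussian observation of $J$ with precision $m/\mathrm{polylog}(m)$. Every algorithm for Gaussian matrices therefore applies to spins.
- **(From Gaussians to spins)** On $\mathcal H(\Lambda)$, precision $m\,\mathrm{polylog}(m)$ yields $m$ Ising samples. Every Gaussian lower bound, statistical or computational, therefore applies to spins.
- **(The range of equivalence)** Both statements hold for $m\ge n\,\mathrm{polylog}(n)$. With precision below a constant multiple of $n$, not even one Ising sample can be simulated.
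- **(Hidden cliques)** The second reduction extends to hidden symmetric random fields. This gives planted clique hardness for the model of [18] when the coupling is polynomially small.

*Organization.* Section 2 reviews earlier work. Section 3 states the equivalence and the algorithms. Section 4 treats random fields. Section 5 states the main lemmas, and Section 6 discusses what remains open. All proofs are in the supplement.

*Notations.* We write $\|\cdot\|$ for the Euclidean or operator norm, $\|\cdot\|_F$ for the Frobenius norm, and $W_2$ for the quadratic Wasserstein distance. The law on $\{-1,1\}$ with mean $\tanh a$ is $\mathrm{Rad}(a)$. Row $i$ of $J$ without its diagonal entry is $J_i\in\mathbb R^{n-1}$, and likewise for $Y$. Constants $c,C$ depend only on $\Lambda$. Numbered constants are fixed, while the others may change from line to line. Throughout, $n\ge2$.

## 2. Related Work

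Inference in Ising models has mostly been studied one problem at a time. Examples are sparse graph recovery [26], block recovery [5], structure detection [12] and hidden cliques [18]. Gaitonde and Mossel [16] show that a bounded covariance suffices for learning by logistic regression. Our class $\mathcal J(\Lambda)$ and our anti-concentration lemma are close to their setting. Limits of experiments for Ising models on inhomogeneous random graphs are obtained in [24].

Cao, Neykov and Liu [12] prove computational lower bounds for zero field ferromagnets from a conjecture on sparse PCA. Their setting has $\|J\|_F\le1/2$ and planted graphs on $o(\sqrt n)$ vertices. Our reduction has neither restriction, and it allows both signs and random fields.

The comparison of experiments goes back to Blackwell and Le Cam [20]. Classical equivalence theorems, such as [10, 17], concern smooth parameters whose effective dimension is well below the sample size. Efficient reductions entered high dimensional statistics through planted clique [4, 22, 7, 8], and [21] constructs them between several location families.

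The results closest to ours connect the spiked Wigner model with the spiked covariance model. Brennan and Bresler [6] give one direction and Bresler and Harbuzova [9] give the other, each on part of the parameter range. Those results concern one sparse spike and Gaussian samples. To our knowledge, no such equivalence was known for Ising models.

Several of our ingredients are borrowed. The gradient step resembles contrastive divergence [19], and its invariance comes from the conservation principle behind Creutz's demon algorithm [14]. Gaussian auxiliary variables that make spins independent are used for sampling in [23]. We also use Gaussian cloning [7] and the representation of the logistic law as a Gaussian scale mixture [3].

## 3. Major Results

Table 1 summarizes the results of this section.

**Table 1. Reductions between the two experiments.**

| Direction | Class | Condition | Result |
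|---|---|---|---|
| Ising to Gaussian | $\mathcal J(\Lambda)$ | $m\gtrsim M\log^5M$ and $M\gtrsim n\log^5M$ | Theorem 3.1 |
| Gaussian to Ising | $\mathcal H(\Lambda)$ | $M\gtrsim m\log^2(mn)+n\log^3(mn)$ | Theorem 3.2 |
| Gaussian to Ising is impossible | $\mathcal H(4)$ | $M\le cn$ | Proposition 3.4 |

### 3.1 Overview of Techniques

*An Invariant Gaussian Law.* We do not try to show that some estimator is approximately normal. We build a Markov chain, driven by fresh samples, for which a Gaussian law centered at $J$ is invariant although $J$ is unknown. For logistic data, the chain adds the sufficient statistic of the responses to the current estimate. It then resamples the responses given this sum and subtracts their new statistic. The unknown parameter enters the likelihood only through the conserved sum.

*Hubbard-Stratonovich Transformation.* Each spin is a response for its own row of $J$ and a covariate for the other rows, so the $n$ logistic regressions are dependent. We separate them by the following identity. Let $\sigma$ have law proportional to $\exp(\frac12\sigma^\top A\sigma+\langle f,\sigma\rangle)$, and let $K=A+\lambda I\succ0$. Then
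$$y\mid\sigma\sim N(K\sigma,K)\quad\Longrightarrow\quad\sigma\mid y\sim\bigotimes_i\mathrm{Rad}(f_i+y_i).\tag{HS}$$
Indeed, the density of $y$ contributes $\exp(\langle y,\sigma\rangle-\frac12\sigma^\top K\sigma)$, which cancels the quadratic term.

Drawing $y$ seems to require the unknown couplings. We show that a Gaussian observation of them is enough. We apply (HS) only inside small blocks, so this observation can be split off from the current estimate at little cost.

*Contraction by Smoothing.* A little Gaussian noise is added after each step. It lets us represent a change in the law of the discrete responses as a small transport of mass. The chain then contracts in $W_2$ and forgets its initial state in logarithmically many rounds.

*Glauber Dynamics with Noisy Fields.* In the other direction, a Glauber update needs only a noisy value of one local field. The Gaussian observation can answer such queries as long as their total Gram matrix stays below its precision.

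### 3.2 Upper Bounds: From Spins to Gaussians

**Theorem 3.1.** *For every $\Lambda\ge 1$ there is $C$ with the following property. Let $M\ge n$ and $\ell=\lceil\log M\rceil$. If $M\ge Cn\ell^5$ and $m\ge CM\ell^5$, then Algorithm 1 is a reduction from $\mu_J^{\otimes m}$ to $\gamma_{J,M}$ over $\mathcal J(\Lambda)$ with error $1/M$.*

No mixing assumption is needed here. The constants $c_0,C_D,C_q$ below are chosen in the proof. Take a prime $q\in[C_q\ell^4,2C_q\ell^4]$ and set
$$d=2\ell,\quad T=10\ell,\quad D=C_D\ell,\quad B=\lfloor c_0M/q\rfloor,\quad N=qB,\quad\eta=M/D,\quad M_r=4M-2r\eta .$$
Assign to the vertices distinct polynomials $p_i$ of degree less than $d$ over $\mathbb F_q$. The $q^2$ *blocks* are the sets $\{i:p_i(a)=b\}$ for $a,b\in\mathbb F_q$. Each vertex lies in exactly $q$ blocks, and two vertices share at most $d$ blocks.

> **Algorithm 1: Ising to Gaussian**
>
> Set $Y=0$. For $r=0,\dots,D-1$, put $P=M_r-\eta$ and perform the following round.
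>
> 1. Treat each entry of $Y$ as having precision $M_r$. By Lemma IV.1, split it into one copy of precision $P$ and $dT$ copies of precision $M'=\eta/(dT)$. Call the matrix of first copies $Y'$, and project each of its rows onto the ball of radius $2\Lambda$.
> 2. For each block $R$, take $B$ fresh samples as the columns of a matrix $\Sigma^R$. Form $R\times R$ matrices $G_0,\dots,G_{T-1}$ from unused copies, with independent $N(0,1/M')$ diagonal entries. Apply (5.2) to the rows of $\Sigma^R$ indexed by $R$, obtaining offsets $y^R\in\mathbb R^{R\times B}$.
> 3. For each vertex $i$, collect the $N$ samples of the blocks $R\ni i$. A sample $\sigma$ supplies the response $\sigma_i$, the corresponding offset in row $i$ of $y^R$, and the covariate $(\sigma_j1_{j\notin R})_{j\ne i}$. Stack these as $s_i$, $y_i$ and $X_i$.
> 4. Obtain the new row $Y_i$ by applying (5.1) to $Y_i'$ with these data and $v=1/M_{r+1}-1/P$. If $\|X_i\|^2>P/2$, use $s'=s$ in (5.1).
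>
> Add independent $N(0,1/(2M))$ noise to all entries and output $Y$.

### 3.3 Lower Bounds: From Gaussians to Spins

**Theorem 3.2.** *For every $\Lambda\ge1$ there is $C$ with the following property. Let $\ell=\lceil\log(mn)\rceil$. If $M\ge C\ell^2(m+n\ell)$, then Algorithm 2 with $h=0$ is a reduction from $\gamma_{J,M}$ to $\mu_J^{\otimes m}$ over $\mathcal H(\Lambda)$ with error $1/(mn)$.*

> **Algorithm 2: Gaussian to Ising**
>
> Let $\tau=C'\ell$ and $L=C'n\ell$ for a large integer constant $C'$. Start from a uniform $\sigma$ and repeat the following $mL$ times. Output $\sigma$ after every $L$ steps.
>
> 1. Choose a uniform vertex $i$ and put $x=\sigma_{-i}$. Abort if the queries to row $i$, including this one, violate $\tau\sum xx^\top\preceq(M/2)I$.
> 2. By Lemma IV.1, extract $w\sim N(\langle J_i,x\rangle,1/\tau)$ from row $i$.
> 3. Draw $\psi$ from the Kolmogorov distribution and $z\sim N(0,1)$. Set $\sigma_i=\operatorname{sign}\big(w+h_i+(\psi^2-1/\tau)_+^{1/2}z\big)$.

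### 3.4 The Equivalence and Its Range

Composing a procedure with either reduction gives the following.

**Corollary 3.3.** *Let $m\ge Cn\log^{10}m$ with $m\geq n$, and put $M_-=m/(C'\log^5m)$ and $M_+=C'm\log^2m$, for suitable constants $C,C'$. Consider any decision problem on a subset of $\mathcal H(\Lambda)$ with loss in $[0,1]$.*

1. *Every Gaussian procedure at precision $M_-$ yields an Ising procedure with $m$ samples.*
2. *Every Ising procedure with $m$ samples yields a Gaussian procedure at precision $M_+$.*

*In both cases the risk at each $J$ grows by at most $1/M_-$, and the running time grows by a polynomial in $m$.*

Thus minimax risks, Bayes risks and their polynomial time versions all transfer. For example, Theorem 3.1 gives an efficient estimator with operator norm error $O(\sqrt{n\log^5m/m})$. It also gives a Gaussian pivot with known variance for every linear functional of $J$.

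**Proposition 3.4.** *There is an absolute $c>0$ such that the following holds for large $n$ and $M\le cn$. No Markov kernel, efficient or not, maps $\gamma_{J,M}$ to within total variation $c$ of $\mu_J$ for all $J$ with $\|J\|\le1/4$.*

## 4. Random Field and the Hidden Clique

Let $\nu$ be a symmetric law on $\mathbb R$ that can be sampled. For each observation, draw a hidden field $h\sim\nu^{\otimes n}$, and then draw $\sigma$ from
$$\mu_{J,h}(\sigma)\propto\exp\big(\tfrac12\sigma^\top J\sigma+\langle h,\sigma\rangle\big).$$
Write $\mu_J^\nu$ for the marginal law of $\sigma$.

**Theorem 4.1.** *Fix $\omega<1$. Over the matrices with $\max_i\sum_j|J_{ij}|\le\omega$, Theorem 3.2 holds with $\mu_J^\nu$ in place of $\mu_J$. The constant depends only on $\omega$. The algorithm restarts with a fresh $h$ and a fresh uniform $\sigma$ after every $L$ steps.*

The testing problem of [18] has $J=0$ under the null. Under the alternative, $J_{ij}=\theta_1/k$ for distinct $i,j$ in an unknown set of size $k$, and $J_{ij}=0$ otherwise. Tests are *powerful* if the sum of their two worst case errors tends to $0$. They are *powerless* if this sum is at least $1-o(1)$.

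The *planted clique conjecture* states that, for every $\epsilon>0$, randomized polynomial time tests are powerless to distinguish $G(N_0,1/2)$ from the same graph with a planted clique of size at most $N_0^{1/2-\epsilon}$.

**Theorem 4.2.** *Fix $a\in(0,1)$, $b>\max(0,a-\frac12)$ and $g>0$. Let $\theta_1=n^{-b}$, $m=\lceil n^g\rceil$ and*
$$g^*=2b+2\min(a,1-a).$$

1. *Let $g<g^*$ and assume the planted clique conjecture. There is a sequence $k\sim n^a$ for which all polynomial time tests are powerless, for every $\nu$ as above.*
2. *Let $g>g^*$, $k\sim n^a$ and $h=0$. Then some polynomial time test is powerful.*

For $h=0$, scanning the output of Algorithm 1 over all $k$-sets is powerful when $g>\max(1,a+2b)$. Part 1 therefore exhibits a statistical-computational gap whenever $a<2/3$ and $g^*>1$.

## 5. The Invariance and Contraction Lemmas

Let $X\in\mathbb R^{N\times p}$ satisfy $\|X\|^2\le P/2$. Given offsets $y\in\mathbb R^N$, responses $s\in\{-1,1\}^N$ and a current value $Y\in\mathbb R^p$, define
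$$\begin{gathered}\xi\sim N(0,I-XX^\top/P),\qquad\varphi=XY+y+s+\xi,\qquad s'\sim\bigotimes_t\mathrm{Rad}(\varphi_t),\\ Y^+=Y+X^\top(s-s')/P+\zeta,\qquad\zeta\sim N(0,vI).\end{gathered}\tag{5.1}$$

**Lemma 5.1 (Invariance).** *Let $s\sim\bigotimes_t\mathrm{Rad}((X\beta+y)_t)$ and $Y\sim N(\beta,I/P)$ be independent. Then $Y^+\sim N(\beta,(1/P+v)I)$.*

Write $\Omega(\varphi)=\operatorname{diag}(\operatorname{sech}^2\varphi_t)$. For fixed $X,s,\xi$, let $\pi(Y,y)$ be the law of $Y^+$.

**Lemma 5.2 (Contraction).** *Suppose that the rows of $X$ have squared norm at most $n$, that $\|X\|^2\le C_1N$, and that $v\ge6n/P^2$. Suppose that $X^\top\Omega(\varphi)X\succeq c_1NI$ for every $\varphi$ on the segment joining the fields of $(Y,y)$ and $(\tilde Y,\tilde y)$. If $a:=N/P\le c_1/(2C_1^2)$, then*
$$W_2\big(\pi(Y,y),\pi(\tilde Y,\tilde y)\big)\le(1-c_1a/2)\|Y-\tilde Y\|+a\sqrt{2C_1/N}\,\|y-\tilde y\| .$$

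We next construct the offsets. Let $T\ge2$ and $\delta^2=1/(4T)$. Define real coefficients $\alpha_j$ by
$$f(z)=\Big(1+\frac z4-\delta^2\sum_{j=0}^{T-1}z^{2j}\Big)^{1/2}=\sum_{j\ge0}\alpha_jz^j .$$
On the closed unit disc, the radicand is within $1/2$ of $1$. Hence $f$ is holomorphic there, $|f|\le2$, and $|\alpha_j|\le2$.

Put $\lambda_0=4\sqrt\Lambda$, $\lambda_1=\sqrt\Lambda$, and $\lambda_j=0$ for $j\ge2$. Let $\Pi$ truncate singular values at $\rho=C_2\sqrt B$. Let $\Sigma\in\{-1,1\}^{R\times B}$, and let $Z,Z_0,\dots,Z_{T-1}$ be independent standard Gaussian matrices of the same shape. Set $V_T=\Pi(\alpha_TZ)$ and, for $j=T-1,\dots,0$,
$$V_j=\Pi\bigg(\frac{G_jV_{j+1}}{4\Lambda}+Z_j\Big(\delta^2I-\frac{V_{j+1}^\top V_{j+1}}{16\Lambda^2M'}\Big)^{1/2}+\alpha_jZ+\lambda_j\Sigma\bigg),\qquad y=4\sqrt\Lambda\,V_0 .\tag{5.2}$$

**Lemma 5.3 (Offsets).** *Given $\Lambda$ and $C_1$, there are $C_2$ and $C$ such that the following hold whenever $|R|\le B$, $\|\Sigma\|^2\le C_1B$ and $M'\ge CBT$.*

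1. *Let $J_{RR}$ be symmetric with norm at most $\Lambda$. Let the $G_j$ be $J_{RR}$ plus independent $N(0,1/M')$ entries. Put $K=16\Lambda I+J_{RR}$. Then $y$ is within total variation $C(B4^{-T}+Te^{-B/2})$ of a matrix with independent columns $N(K\sigma_t,K)$, where $\sigma_t$ are the columns of $\Sigma$.*
2. *Suppose that $\|G_j\|\le2\Lambda$ and $\|Z_j\|\le3\sqrt B$ for all $j$. Adding any one matrix $\Delta$ to all the $G_j$ changes $y$ by at most $C\sqrt B\|\Delta\|_F$ in Frobenius norm.*

## 6. Discussions

*Constant coupling and the critical temperature.* Theorem 4.2 does not cover constant $\theta_1$. There the expected efficient rate is $\min(k^2,n^2/k^2)\le n$, which lies outside the range of the equivalence. At the critical and low temperatures the covariance is unbounded, so our theorems do not apply. Computational lower bounds at constant high temperature and at criticality are not settled here.

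*External fields.* Theorem 3.1 is proved for zero field. With hidden random fields the marginal law need not be an Ising model, and we obtain only the direction in Theorem 4.1.

*The logarithmic factors.* We have not optimized the powers of the logarithm. It would be interesting to know whether a constant factor in the sample size suffices.

## Supplement

### I. Proof of Results in Section 3

#### I.i Proof of Theorem 3.1

Take $C_1,c_2$ from Lemma III.2 and $C_2$ from Lemma 5.3. Step 2 produces a constant $c_1$ depending only on $\Lambda$, and we set $c_0=c_1/C_1^2$. We then choose a large integer $C_D$, a larger $C_q$, and finally the constant of the theorem.

These choices give
$$M'\ge CBT,\qquad B\ge Cn\ell,\qquad \eta\ge6n,\qquad q\ge Cd$$
for any required $C$. Also $2M\le P\le4M$, so $c_0/8\le a=N/P\le c_1/(2C_1^2)$. Moreover $v\ge\eta/P^2\ge6n/P^2$. The algorithm uses $Dq^2B\le CM\ell^5$ samples.

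Call an event *rare* if its probability is at most $M^{-10}$. Each step below involves at most $M^2$ rare events.

**1. One round preserves the Gaussian law.** Suppose the input to round $r$ has law $\gamma_{J,M_r}$. By Lemma IV.1, the copies in line 1 are independent Gaussian observations of $J$. The event that a given row of $Y'$ is moved by the projection is rare.

By Lemmas III.2 and 5.3(1), we may replace the offsets of each block by exact draws from $N(K\sigma_R,K)$, at a total variation cost of a rare event per block. These draws are conditionally independent given the samples, and they are independent of $Y'$.

Condition on all offsets and, in each sample, on the spins outside its block. Apply (HS) with $A=J_{RR}$ and $f=J_{RR^c}\sigma_{R^c}$. All responses become independent, and
$$s_i\sim\bigotimes_t\mathrm{Rad}\big((X_iJ_i+y_i)_t\big).$$
The matrices $X_i$ are fixed by the conditioning. By Lemma 5.1, the new rows are independent with laws $N(J_i,I/M_{r+1})$. This is also true of rows for which $s'=s$ is used. Hence the output is within $M^{-8}$ of $\gamma_{J,M_{r+1}}$.

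**2. The designs are well conditioned.** Let $\mathcal G$ be the event that:

- both conclusions of Lemma III.2 hold in every block;
- $\|G_j\|\le2\Lambda$ and $\|Z_j\|\le3\sqrt B$ for all $j$ and all blocks;
- $\|\xi\|\le2\sqrt N$ in every row.

For input $\gamma_{J,M_r}$, Lemmas III.2 and IV.2 give $\mathbb P(\mathcal G^c)\le M^{-8}$.

On $\mathcal G$ we have $\|X_i\|^2\le qC_1B=C_1N\le P/2$. For *any* input, the truncations give $\|Y_i'\|\le2\Lambda$ and $\|y_i\|\le4\sqrt{\Lambda q}\,\rho$. Therefore, for a run on any input with the same samples and the same $\xi$, the field in (5.1) satisfies $\|\varphi\|\le C_3\sqrt N$. The same bound holds on segments between such fields.

Fix a unit vector $u$ indexed by the vertices other than $i$. Since $\sum_{R\ni i}\|u_R\|^2\le d$ and $q\ge4d$, at least $q/2$ blocks $R\ni i$ satisfy $\|u_{R^c}\|^2\ge1/2$. By Lemma III.2, at least $c_2N/2$ rows $x_t$ of $X_i$ satisfy $|\langle u,x_t\rangle|\ge c_2/\sqrt2$.

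At most $c_2N/4$ indices have $|\varphi_t|>H:=2C_3/\sqrt{c_2}$. Consequently
$$X_i^\top\Omega(\varphi)X_i\succeq c_1NI,\qquad c_1=\tfrac18c_2^3\operatorname{sech}^2H .$$

**3. One round contracts.** Run round $r$ on $Y\sim\gamma_{J,M_r}$ and on an arbitrary input $\tilde Y$, which may depend on $Y$. Use the same samples and the same randomness, except for $s'$ and $\zeta$. Let $\Delta=\tilde Y-Y$, with zero diagonal, and let $\mathcal G$ refer to the run on $Y$.

By (IV.1), corresponding copies in the two runs differ by the corresponding entry of $\Delta$. Projections do not increase distances. On $\mathcal G$, Lemma 5.3(2) gives
$$\sum_i\|y_i-\tilde y_i\|^2\le CB\sum_R\|\Delta_{RR}\|_F^2\le CBd\,\|\Delta\|_F^2 .$$
Condition on both inputs and the shared randomness, and couple each pair of output rows optimally. By Lemma 5.2 and Minkowski's inequality, on $\mathcal G$ the root mean square Frobenius distance between the outputs is at most
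$$\big(1-c_1a/2+Ca\sqrt{d/q}\big)\|\Delta\|_F\le(1-c_3)\|\Delta\|_F,\qquad c_3=c_0c_1/32 .$$

**4. Iteration.** Let $\tilde Y_r$ be the state of the algorithm after $r$ rounds. We claim that it can be coupled with some $Y_r\sim\gamma_{J,M_r}$ and an event $\mathcal E_r$ so that
$$\mathbb P(\mathcal E_r^c)\le2rM^{-8},\qquad\mathbb E\big[\|Y_r-\tilde Y_r\|_F^2\,1_{\mathcal E_r}\big]\le2\Lambda^2M(1-c_3)^{r}.$$
For $r=0$, this follows from $\tilde Y_0=0$ and $\mathbb E\|Y_0\|_F^2\le n\Lambda^2+n$.

For the inductive step, use the coupling of Step 3. By Step 1, the output of the run on $Y_r$ can be coupled with $Y_{r+1}\sim\gamma_{J,M_{r+1}}$ so that they agree except with probability $M^{-8}$. Let $\mathcal E_{r+1}$ be the intersection of this agreement with $\mathcal E_r$ and $\mathcal G$. The claim follows.

For large $C_D$, the second bound is at most $M^{-5}$ at $r=D$. Since $M_D=2M$, the final noise maps $Y_D$ exactly to $\gamma_{J,M}$. Two Gaussians with covariance $I/(2M)$ and means $Y,\tilde Y$ are within total variation $\sqrt M\|Y-\tilde Y\|_F$. The total error is therefore at most $2DM^{-8}+M^{-2}\le1/M$. ∎

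#### I.ii Proof of Theorem 3.2

By Lemma IV.1, until it aborts the algorithm behaves as if each $w$ were a fresh draw from $N(\langle J_i,x\rangle,1/\tau)$. If $\psi^2\ge1/\tau$, the new spin has the conditional law of $\operatorname{sign}(\langle J_i,x\rangle+h_i+\psi z)$.

By Lemma IV.3, the latter variable has law $\mathrm{Rad}(\langle J_i,x\rangle+h_i)$, and $\mathbb P(\psi^2<1/\tau)\le C\sqrt\tau e^{-\tau}$. We may therefore couple the algorithm with exact Glauber dynamics, with failure probability $CmL\sqrt\tau e^{-\tau}$ apart from aborts.

Let $\epsilon=\Lambda ne^{-L/(\Lambda n)}$. The outputs of the exact chain are within $m\epsilon$ of $\mu_J^{\otimes m}$. It remains to bound the probability that the exact chain triggers an abort.

Divide its trajectory into $m$ segments of length $L$. Except with probability $mn2^{-6C'\ell}$, no vertex is chosen more than $6C'\ell$ times in any segment. Let $Q_{i,e}$ be the sum of $xx^\top$ over the updates of $i$ in segment $e$. Set it to zero if $i$ is chosen more than $6C'\ell$ times in that segment. Then $\|Q_{i,e}\|\le6C'n\ell$.

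Among segments $2,\dots,m$, those of a given parity are separated by $L$ steps. They are jointly within $m\epsilon$ of independent stationary segments. For a stationary segment,
$$\mathbb EQ_{i,e}\preceq(L/n)\Lambda I=C'\ell\Lambda I .$$
Apply the matrix Chernoff bound of Lemma IV.2 to each parity, add the first segment, and take a union bound over $i$. With failure probability at most $2m\epsilon+1/(4mn)$,
$$\max_i\Big\|\sum_eQ_{i,e}\Big\|\le C\ell(m+n\ell).$$
Multiplying by $\tau$ gives at most $M/2$, so no abort occurs. For large $C'$, the errors sum to at most $1/(mn)$. ∎

#### I.iii Proof of Proposition 3.4

Draw the $J_{ij}$, $i<j$, independently from $N(0,1/(100n))$. With probability $1-e^{-\Omega(n)}$, we have $\|J\|\le1/4$ and $\min_i\|J_i\|\ge1/20$. Such matrices lie in $\mathcal H(4)$. By Lemma III.1 they satisfy
$$\mathbb E_J[\sigma^\top J\sigma]=\sum_i\mathbb E_J\big[(J\sigma)_i\tanh((J\sigma)_i)\big]\ge c'n .$$
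Also $|\sigma^\top J\sigma|\le n/4$ for these matrices. A kernel with error at most $c$ would therefore produce $\hat\sigma$ with
$$\mathbb E[\hat\sigma^\top J\hat\sigma]\ge(c'-c/2-o(1))n .$$

On the other hand, $\hat\sigma$ and $J$ are independent given $Y$. Hence $\mathbb E[\hat\sigma^\top J\hat\sigma]\le n\,\mathbb E\|\mathbb E[J\mid Y]\|$. The matrix $\mathbb E[J\mid Y]$ is symmetric with zero diagonal. Its entries above the diagonal are independent centered Gaussians of variance at most $M/n^2$. Its expected norm is thus at most $C\sqrt{M/n}\le C\sqrt c$. This is a contradiction for small $c$. ∎

### II. Proof of Results in Sections 4 and 5

#### II.i Proof of Theorem 4.1

Follow the proof of Theorem 3.2. With restarts, the segments are independent. Lemma III.3 gives the required mixing bound for every $h$. It also bounds $\mathbb E[\sigma\sigma^\top]$ at every time within a segment, so $\mathbb EQ_{i,e}\preceq C\ell I$. The rest of the argument is unchanged. ∎

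#### II.ii Proof of Theorem 4.2

**1. Hardness.** We first reach the Gaussian experiment by the standard route of [22, 7, 8]. Fix a small $\epsilon>0$.

- If $a<1/2$, let $r=1$ and $N_0=\lfloor n^{2a+\epsilon}/4\rfloor$.
- If $a\ge1/2$, let $r=\lceil n^{2a-1+\epsilon}\rceil$ and $N_0=\lfloor n/(4r)\rfloor$.

Put $\kappa=\lfloor n^a/r\rfloor$, $k=\kappa r$ and $n'=4N_0r\le n$. Then $\kappa^2/N_0=O(n^{-\epsilon})$, so the conjecture applies to a $\kappa$-clique on $N_0$ vertices.

Given such an instance, add $3N_0$ vertices with independent fair edges. Draw $t\sim\mathrm{Bin}(4N_0,1/2)$, which is at least $N_0$ with probability $1-o(1)$. Put ones on the diagonal at all old vertices and at $t-N_0$ new ones, and relabel uniformly.

The laws $\mathrm{Bin}(4N_0,1/2)-\kappa$ and $\mathrm{Bin}(4N_0-\kappa,1/2)$ are within $O(\kappa/\sqrt{N_0})$ in total variation. Up to error $o(1)$, we therefore have a symmetric matrix of fair bits. Under the alternative it has an all-ones principal $\kappa\times\kappa$ block, including the diagonal.

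Apply Lemma IV.4 to each entry on or above the diagonal. Split each resulting Gaussian into $2r^2$ copies of equal precision. Replace each vertex by $r$ vertices, fill the off-diagonal cells with the corresponding copies, and multiply by $\theta_1/(k\mu)$. Up to error $o(1)$, this gives $\gamma_{J,M}$ on $n'$ vertices, where $J$ is zero or a hidden $k$-clique matrix and
$$M=\frac{\kappa^2\mu^2}{2\theta_1^2}=n^{g^*-O(\epsilon)} .$$

The assumptions give $g^*>g$ and $g^*>\min(2a,1)$. For small $\epsilon$, $M$ therefore exceeds $m+n'$ by a power of $n$. Apply Theorem 4.1 with $\omega=1/2$.

Append $n-n'$ independent fair spins to each sample, and apply one uniform permutation to all samples. An uncoupled spin is fair because $\nu$ is symmetric. We obtain the null, or the alternative with a uniform hidden set, up to error $o(1)$. A test that is not powerless would thus contradict the conjecture.

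**2. Efficient tests.** Let $a\le1/2$. Griffiths' inequality gives $\mathbb E\sigma_i\sigma_j\ge\tanh(\theta_1/k)$ inside the clique. By Hoeffding's inequality, thresholding the largest empirical correlation is powerful when $m\gg k^2\theta_1^{-2}\log n$.

Let $a>1/2$. Then $g>g^*>1$, so Theorem 3.1 applies with $M=n^{g-o(1)}$. The sum $\sum_{i\ne j}Y_{ij}$ has standard deviation at most $n/\sqrt M$. Its mean is $0$ under the null and $\theta_1(k-1)\gg n/\sqrt M$ under the alternative. ∎

#### II.iii Proof of Lemma 5.1

Put $U=Y+X^\top s/P$. The joint density of $(U,s)$ is proportional to
$$\exp\Big(P\langle\beta,U\rangle-\frac P2\|U\|^2\Big)\exp\Big(\langle XU+y,s\rangle-\frac{s^\top XX^\top s}{2P}\Big).$$
Let $K=I-XX^\top/P$ and $w=Ks+\xi$. By (HS), given $(U,w)$, the coordinates of $s$ are independent with fields
$$XU+y+w=XY+y+s+\xi=\varphi .$$
Thus $(U,s')$ and $(U,s)$ have the same law. It follows that $U-X^\top s'/P$ has the law of $Y$. Adding $\zeta$ finishes the proof. ∎

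#### II.iv Proof of Lemma 5.2

Interpolate linearly between $(Y,y)$ and $(\tilde Y,\tilde y)$, with time $u\in[0,1]$. Write $\Delta=\tilde Y-Y$ and $e=\tilde y-y$, so that $\dot\varphi=X\Delta+e$. Let $w$ denote the output at time $u$.

For $r\in[-1,1]$, let $w^{t,r}=w+(s_t'-r)x_t/P$. This is the output with $s_t'$ replaced by $r$. For a smooth compactly supported function $F$,
$$\frac d{du}\mathbb EF(w)=\mathbb E\langle\Delta,\nabla F(w)\rangle+\frac12\sum_t\dot\varphi_t\operatorname{sech}^2(\varphi_t)\,\mathbb E\big[F(w^{t,1})-F(w^{t,-1})\big].$$
By the fundamental theorem of calculus and a Gaussian change of measure in $\zeta$,
$$\frac12\mathbb E\big[F(w^{t,1})-F(w^{t,-1})\big]=-\frac1{2P}\int_{-1}^1\mathbb E\langle x_t,\nabla F(w^{t,r})\rangle\,dr=-\frac1P\mathbb E\big[L_t\langle x_t,\nabla F(w)\rangle\big],$$
where
$$L_t=\frac12\int_{-1}^1\exp\Big(\frac{\langle b_{t,r},\zeta\rangle}v-\frac{\|b_{t,r}\|^2}{2v}\Big)dr,\qquad b_{t,r}=\frac{(s_t'-r)x_t}P .$$
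We have $\mathbb EL_t=1$ and $\mathbb EL_t^2\le\exp(4n/(P^2v))\le2$.

Consequently $\frac d{du}\mathbb EF(w)=\mathbb E\langle\mathsf v,\nabla F(w)\rangle$ for the random vector
$$\mathsf v=\Delta-P^{-1}X^\top\Omega\operatorname{diag}(L_t)\,\dot\varphi,\qquad\Omega=\Omega(\varphi).$$
Separating its mean from its fluctuation, and using $\operatorname{Var}L_t\le1$, gives
$$\mathbb E\|\mathsf v\|^2\le\big\|\Delta-P^{-1}X^\top\Omega\dot\varphi\big\|^2+P^{-2}\|X\|^2\|\dot\varphi\|^2 .$$
The eigenvalues of $X^\top\Omega X/P$ lie in $[c_1a,C_1a]\subset[0,1/2]$. Substitute $\dot\varphi=X\Delta+e$ and apply the triangle inequality:
$$(\mathbb E\|\mathsf v\|^2)^{1/2}\le\big((1-c_1a)^2+C_1^2a^2\big)^{1/2}\|\Delta\|+a\sqrt{2C_1/N}\,\|e\| .$$
Since $c_1\le C_1$ and $2C_1^2a\le c_1$, the first coefficient is at most $(1-c_1a)^{1/2}\le1-c_1a/2$.

The laws of $w$ solve the continuity equation with velocity $\mathbb E[\mathsf v\mid w]$. Jensen's inequality and Lemma IV.5 complete the proof. ∎

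#### II.v Proof of Lemma 5.3

Put $A=J_{RR}/(4\Lambda)$ and $A_j=G_j/(4\Lambda)$, so that $\|A\|\le1/4$. Since $M'\ge CBT$, the matrix under the square root in (5.2) is always at least $\delta^2I/2$.

**Part 1.** Define $Z_j'$ by
$$\delta Z_j'=(A_j-A)V_{j+1}+Z_j\Big(\delta^2I-\frac{V_{j+1}^\top V_{j+1}}{16\Lambda^2M'}\Big)^{1/2}.$$
Given all earlier steps, the rows on the right are independent $N(0,\delta^2I)$ vectors. Thus $Z,Z_0',\dots,Z_{T-1}'$ are independent standard Gaussian matrices, and
$$V_j=\Pi(AV_{j+1}+\delta Z_j'+\alpha_jZ+\lambda_j\Sigma).$$
Except with probability $(T+1)e^{-B/2}$, all these Gaussian matrices have norm at most $3\sqrt B$. The argument of $\Pi$ then has norm at most $\rho/4+9\sqrt B+4\sqrt{\Lambda C_1B}$, which is at most $\rho$ for large $C_2$. So no truncation occurs, and
$$y=K\Sigma+4\sqrt\Lambda\Big(\sum_{j\le T}\alpha_jA^jZ+\delta\sum_{j<T}A^jZ_j'\Big).$$

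The right side has independent Gaussian columns. Since $\|\sum_{j>T}\alpha_jA^j\|\le4^{-T}$, their covariance is
$$16\Lambda\Big(f(A)^2+\delta^2\sum_{j<T}A^{2j}+O(4^{-T})\Big)=K+O(\Lambda4^{-T})$$
in operator norm. The total dimension is at most $B^2$, and $K\succeq15\Lambda I$. Pinsker's inequality bounds the distance to the exact Gaussian law by $CB4^{-T}$.

**Part 2.** Let $\tilde V_j$ be the perturbed iterates, and put $e_j=\|V_j-\tilde V_j\|_F$, so that $e_T=0$. The map $\Pi$ is the Frobenius projection onto a convex set, hence nonexpansive.

For $Q,Q'\succeq\delta^2I/2$ we have $\|Q^{1/2}-Q'^{1/2}\|_F\le\|Q-Q'\|_F/(\sqrt2\delta)$. Using $\|A_j\|\le1/2$ and $\|V_{j+1}\|,\|\tilde V_{j+1}\|\le\rho$, we obtain
$$e_j\le\frac{e_{j+1}}2+\frac{\rho\|\Delta\|_F}{4\Lambda}+3\sqrt B\,\frac{2\rho\,e_{j+1}}{16\Lambda^2M'\sqrt2\,\delta}\le\frac34e_{j+1}+\frac{\rho\|\Delta\|_F}{4\Lambda}.$$
Hence $e_0\le\rho\|\Delta\|_F/\Lambda$. ∎

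### III. Proof of Minor Lemmas

**Lemma III.1.** *There is $c>0$ such that $\mu_J(|\langle u,\sigma\rangle|\ge c)\ge c$ for all $J\in\mathcal J(\Lambda)$ and all unit vectors $u$.*

*Proof.* Apply (HS) with $K=J+2\Lambda I$. Then $\mathbb Ey_i^2\le9\Lambda^3+2\Lambda$, so $\mathbb E\operatorname{sech}^2y_i\ge c'$.

Let $\sigma,\sigma'$ be conditionally independent copies given $y$, and put $F=\langle u,\sigma-\sigma'\rangle$. Given $y$, this is a sum of independent symmetric variables bounded by $2|u_i|$. Hence $\mathbb EF^2\ge2c'$ and $\mathbb EF^4\le48$.

The Paley-Zygmund inequality gives $\mathbb P(F^2\ge c')\ge c'^2/48$. On this event, one of $|\langle u,\sigma\rangle|$ and $|\langle u,\sigma'\rangle|$ is at least $\sqrt{c'}/2$. ∎

**Lemma III.2.** *Let $\Sigma$ have $B\ge Cn$ independent columns $\sigma_t\sim\mu_J$, where $J\in\mathcal J(\Lambda)$. With probability at least $1-2ne^{-cB/n}$,*
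$$\|\Sigma\|^2\le C_1B\qquad\text{and}\qquad\#\{t:|\langle u,\sigma_t\rangle|\ge c_2\|u\|\}\ge c_2B\ \text{ for all }u\in\mathbb R^n.$$

*Proof.* The first claim is the matrix Chernoff bound with $C_1=6\Lambda$. The sets in the second claim are unions of two half-spaces, so they form a class of VC dimension $O(n)$. Combine Lemma III.1 with the VC bound in Lemma IV.2. ∎

**Lemma III.3.** *Suppose $\max_i\sum_j|J_{ij}|\le\omega<1$. For every $h$, the law after $t$ Glauber steps is within $ne^{-(1-\omega)t/n}$ of $\mu_{J,h}$. If $h\sim\nu^{\otimes n}$ with $\nu$ symmetric, and the start is uniform and independent of $h$, then $\mathbb E[\sigma^{(t)}\sigma^{(t)\top}]\preceq C_\omega I$ for all $t$.*

*Proof.* Let $o_j(F)$ be the largest change in $F$ caused by flipping spin $j$, and let $\mathsf P_h$ be the transition operator. Flipping spin $j$ changes the update probability at $i$ by at most $|J_{ij}|$. Therefore, coordinatewise,
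$$o(\mathsf P_hF)\le\Gamma\,o(F),\qquad\Gamma=I-(I-|J|)/n,$$
where $|J|$ is the entrywise absolute value. Both the $\ell_1$ and $\ell_2$ operator norms of $\Gamma$ are at most $1-(1-\omega)/n$. The $\ell_1$ bound proves the mixing claim.

Now take $F=\langle u,\cdot\rangle$ with $\|u\|=1$, so that $\|o(F)\|=2$. By symmetry, $\mathbb EF(\sigma^{(t)})=0$. Given $h$ and the start, summing martingale increments bounds the variance by
$$\frac1n\sum_{r\ge0}\|\Gamma^ro(F)\|^2\le\frac4{1-\omega}.$$
The conditional mean is $\mathsf P_h^tF(\sigma^{(0)})$. Changing $\sigma_j^{(0)}$ moves it by at most $(\Gamma^to(F))_j$. By telescoping, changing $h_j$ moves it by at most $n^{-1}\sum_{r\geq0}(\Gamma^ro(F))_j$. These two vectors have norms at most $2$ and $2/(1-\omega)$. The Efron-Stein inequality bounds the variance of the conditional mean, which finishes the proof. ∎

Taking $h=0$ and $t\to\infty$ shows that these matrices lie in $\mathcal H(\Lambda)$ for some $\Lambda=\Lambda(\omega)$.

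### IV. Additional Standard Arguments

**Lemma IV.1 (Gaussian Splitting).** *Let $Y\sim N(\beta,Q^{-1})$, and let $Q=\sum_aQ_a$ with known $Q_a\succeq0$. Without knowing $\beta$, one can generate independent $U_a\sim N(Q_a\beta,Q_a)$.*

*Proof.* The vector $QY$ has the law of $\sum_aU_a$. The conditional law of $(U_a)$ given this sum is Gaussian and does not involve $\beta$. ∎

In the scalar case, independent copies $Y_a\sim N(\beta,1/Q_a)$ are given by
$$Y_a=Y+\varepsilon_a-\sum_b(Q_b/Q)\varepsilon_b,\qquad\varepsilon_a\sim N(0,1/Q_a)\text{ independent}.\tag{IV.1}$$
To answer a query $x$, take $Q_1=\tau xx^\top$ and retain an observation of precision $Q-Q_1\succ0$. The retained observation is independent of the answer, so this can be repeated adaptively.

**Lemma IV.2 (Concentration [25, 27]).**

1. *A standard Gaussian $p\times p'$ matrix has norm at most $\sqrt p+\sqrt{p'}+t$, except with probability $e^{-t^2/2}$.*
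2. *Let $Q_e$ be independent positive semidefinite matrices of size at most $n$, with $\|Q_e\|\le b$. For $t\ge6\|\sum_e\mathbb EQ_e\|$, we have $\mathbb P(\|\sum_eQ_e\|\ge t)\le n2^{-t/b}$.*
3. *For $B$ independent samples from one law and a class of sets of VC dimension $V$, all empirical frequencies are within $C\sqrt{V/B}+t$ of their means, except with probability $e^{-2Bt^2}$.*

**Lemma IV.3 (Logistic Mixture [3]).** *Let $\psi$ have the Kolmogorov distribution,*
$$\mathbb P(\psi\le x)=\frac{\sqrt{2\pi}}x\sum_{j\ge1}e^{-(2j-1)^2\pi^2/(8x^2)} .$$
*If $z\sim N(0,1)$ is independent of $\psi$, then $2\psi z$ is standard logistic.*

**Lemma IV.4 (Rejection Kernel [22, 7]).** *Let $\mu=c/\sqrt{\log N_0}$ for a small absolute constant $c$. There is a polynomial time map that sends a fair bit to $N(0,1)$ and the bit $1$ to $N(\mu,1)$, each up to total variation $O(N_0^{-3})$.*

**Lemma IV.5 (Continuity Equation [1, Theorem 8.3.1]).** *Let $(\pi_u)_{u\in[0,1]}$ be a weakly continuous curve of probability measures with finite second moments. If it solves $\partial_u\pi_u+\nabla\cdot(v_u\pi_u)=0$ in the sense of distributions, then $W_2(\pi_0,\pi_1)\le\int_0^1\|v_u\|_{L^2(\pi_u)}du$.*
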